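\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\nxt}{\mathrm{next}}
\newcommand{\Line}{\textsc{Line}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\title{\bf Hardness of computing $d^{\Omega(d)}$-approximate pure Nash equilibria\\ in polynomial congestion games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Congestion games are the canonical potential games. Computing their pure Nash equilibria is PLS-hard. For polynomial latency functions of degree $d$, an algorithm of Caragiannis, Fanelli, Gravin, and Skopalik from FOCS 2011 computes $d^{O(d)}$-approximate equilibria, and later improvements have not changed this order of growth. We show that it cannot be changed unless every problem in UEOPL (Unique End of Potential Line) is solvable in polynomial time. Precisely, there is a constant $c>0$ such that, for every sufficiently large fixed $d$, computing a $(cd/\log d)^{d/2}$-approximate pure Nash equilibrium is UEOPL-hard. Under this assumption, the best factor achievable in polynomial time is therefore $d^{\Theta(d)}$, in both unweighted and weighted games. The main new ingredient is an amplifier, a tree of teams of players through which players of low cost dictate the strategies of players of higher cost in every approximate equilibrium. To connect amplifiers in series, we use an encoding that contains a probabilistically checkable proof for each of its own symbols.
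\end{abstract}

\section{Introduction}
How close to a pure Nash equilibrium can an efficient algorithm get in a potential game? We study this question for congestion games. Each player selects a set of resources and pays the sum of their latencies, and the latency of a resource depends on the number of its users. Rosenthal~\cite{R73} proved that these games have pure Nash equilibria, but finding one is PLS-complete~\cite{FPT04}, even for linear latencies~\cite{ARV08}. The standard relaxation is a $\rho$-approximate equilibrium, a state in which no player can reduce her cost by a factor larger than $\rho$.

For arbitrary latency functions, this relaxation remains PLS-complete~\cite{SV08}. For polynomials of fixed degree $d$ with non-negative coefficients, however, Caragiannis et al.~\cite{CFGS11} compute $d^{O(d)}$-approximate equilibria in polynomial time. Their algorithm settles the players from the heaviest (those of highest cost) to the lightest, and its analysis shows that light players cannot upset heavy ones. This recipe has since been applied to weighted congestion games~\cite{CFGS15,GNS22} and to constraint satisfaction games~\cite{CFG17}.

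The guarantee of the recipe comes from the quality of local search. Caragiannis and Jiang~\cite{CJ23} showed that local search can be beaten: using semidefinite programming, they improved the factor for cut games from $3$~\cite{BCK10} to $2.7371$. They asked how much closer to exact equilibria one can get, and whether inapproximability can be proved. For polynomial congestion games, the gap behind these questions is superexponential in $d$. Could global optimization replace $d^{O(d)}$ by $2^{O(d)}$, or by a polynomial in $d$?

\paragraph{Our results and techniques.}
We answer this question negatively. For every sufficiently large fixed $d$, computing a $(cd/\log d)^{d/2}$-approximate equilibrium is UEOPL-hard, where $c>0$ is an absolute constant. The reduction is deterministic, the players are unweighted, and all latencies have the form $ax^d$. Giannakopoulos et al.~\cite{GNS22} compute $d^{d+o(d)}$-approximate equilibria in polynomial time, even with weighted players. So, unless UEOPL is contained in FP, the best factor achievable in polynomial time lies between
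\[
d^{\,d/2-o(d)}\qquad\text{and}\qquad d^{\,d+o(d)}
\]
in both models. In contrast, exact equilibria exist in unweighted games, and $d$-approximate equilibria exist in weighted ones~\cite{CF21}.

The class UEOPL of Fearnley et al.~\cite{FGMS20} is contained in $\mathrm{PPAD}\cap\mathrm{PLS}$. It includes the P-matrix linear complementarity problem and finding the sink of a unique sink orientation. The problem we reduce from also captures the relaxed sink-of-verifiable-line problem of~\cite{CHK19}, which is hard under the learning-with-errors and iterated-squaring assumptions~\cite{BCH22}.

A hard instance must let light players control heavy ones. The difficulty is that one player changes a latency by a factor of at most $2^d$, whereas every player tolerates a factor of $\rho\gg 2^d$. Players can therefore stay on unintended strategies and obstruct one another.

Our \emph{amplifier} removes these obstructions. It is a tree of teams of depth $h\approx d/\log d$. Each player either answers a test of a probabilistically checkable proof or \emph{parks}. Inconsistent answers collide on common resources, and so do parked players on a common path of the tree. Unless some team holds a valid proof, a noticeable fraction of the resources carries $h$ players. Now suppose that the players receive a light incentive to follow a valid proof. A player who answers wrongly is not parked, which allows her descendants to become correct. This frees her parking resources, so she prefers to park. Once no teammate answers wrongly, she prefers the correct answer. Hence, in an approximate equilibrium, nobody collides. The resulting drop in latency is large enough to control heavier players.

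An amplifier transmits a single bit but needs a whole proof as input. We close this circle with an encoding that contains a proof for each of its own symbols. A layer of amplifiers then passes a codeword to a layer that is twice as heavy, and polynomially many layers compensate for the exponential loss of weight incurred by evaluating a circuit. Finally, a binary counter turns this mechanism into a search for the end of a line.

\paragraph{Related work.}
The factors of~\cite{CFGS11} were improved in~\cite{FGS14,VS20}. The hardness results for approximate equilibria in~\cite{SV08,CFGS11} use general latencies, negative coefficients, or degrees that grow with the game. For weighted games, deciding whether an approximate equilibrium exists is NP-hard for factors up to roughly $\sqrt d$~\cite{CGGPW23}. Approximating the optimal social cost within a factor below the $(d+1)$-st Bell number is NP-hard~\cite{PG21}; see~\cite{BFGTV24} for the potential function. These optimization results do not imply hardness of finding approximate equilibria.

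Several of our tools have precedents. Circuits are simulated by congestion games in~\cite{SV08}. Our collisions between answers resemble the partition systems of~\cite{F98,PG21}, and nested sets of resources appear in lower bounds for load balancing~\cite{ANR95,CN06}. Reading one value at several thresholds is the idea of the purification gate of~\cite{DFHM24}, and storing checkpoints of a line is familiar from~\cite{BPR15,FGMS20}. Our encoding is assembled from standard algebraic techniques~\cite{BFLS91,ALMSS98,RS97,AS03,STV01}. It follows the approach of relaxed locally correctable codes~\cite{GRR20}, and in particular the consistency walks of~\cite{CGS20}. We prove the precise version that we need.

\paragraph{Roadmap.}
Section~\ref{sec:prelim} contains definitions. Section~\ref{sec:red} describes the reduction and ends with the main result (Theorem~\ref{thm:main}). We analyze amplifiers in Section~\ref{sec:amp} and prove the theorem in Section~\ref{sec:proof}. The encoding is constructed in Section~\ref{sec:code}, and Section~\ref{sec:open} discusses what remains open. The proofs of three elementary claims are in the appendix.

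\section{Preliminaries}\label{sec:prelim}
A \emph{congestion game} has finite sets of players and resources. Each player has an explicit list of strategies, each of which is a set of resources. A \emph{state} specifies one strategy per player. In our games, a resource $e$ with $x$ users has latency $a_ex^d$, where $a_e>0$ is a rational number written in binary. The cost of a player is the total latency of her resources. A \emph{$\rho$-move} is a deviation that lowers her cost by a factor larger than $\rho$. A state without $\rho$-moves is a \emph{$\rho$-approximate (pure Nash) equilibrium}. The degree $d$ is fixed, and the exponents of polynomial running times may depend on it. Constants hidden by $O(\cdot)$ are absolute. Logarithms are binary.

An instance of the problem \Line{} consists of an integer $n$, a string $w_0\in\{0,1\}^n$, and circuits $R(i,w)\in\{0,1\}$ and $\nxt(i,w)\in\{0,1\}^n$. Their arguments are an \emph{index} $i\in\{0,\dots,2^n-1\}$ and a string $w\in\{0,1\}^n$. We call $w$ a \emph{key for $i$} if $R(i,w)=1$, and we require that $w_0$ is a key for $0$. A solution is any of the following:
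\begin{itemize}
\item a key for $2^n-1$;
\item an index $i<2^n-1$ and a key $w$ for $i$ such that $\nxt(i,w)$ is not a key for $i+1$;
\item an index and two different keys for it.
\end{itemize}
This is a convenient form of the forward line problems of~\cite{FGMS20}.

\begin{claim}\label{cl:line}
\Line{} is UEOPL-hard.
\end{claim}

We describe our games as networks of \emph{units}. A unit has players and \emph{sites}. Each site $e$ has a \emph{mass} $\nu_e>0$, and the sites of a unit are partitioned into \emph{ports}. A \emph{probe} belongs to a single player, has a positive \emph{weight}, and is aimed at a port of another unit. A strategy occupies some sites of the player's own unit, uses some of her probes, and may pay a fixed \emph{fee}. If $n_e$ players occupy site $e$, the \emph{level} of a port is
\[
\sum_{e\text{ in the port}}\nu_e\,(n_e+1)^d .
\]

A network defines a congestion game as follows. For each probe $p$ of weight $\omega$ and each site $e$ of its target, there is a resource $(p,e)$ with latency $\omega\nu_ex^d$. It belongs to the strategies that use $p$ or occupy $e$. A fee $F$ is a private resource with latency $Fx^d$.

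\begin{claim}\label{cl:cost}
Using a probe costs its weight times the level of its target. If the probes aimed at a port have total weight at most $W$, then each occupant of a site $e$ of that port pays at most $W\nu_e(n_e+1)^d$ for occupying $e$.
\end{claim}

Note that a player cannot change the level of a port that she probes.

\section{The reduction}\label{sec:red}
Fix an instance of \Line. Keys travel through the game in the following encoded form.

\begin{lemma}\label{lem:code}
For every fixed integer $\ell\ge2$, there are an alphabet $\Sigma\supseteq\{0,1\}$ and an integer $k$, with $\ell\le|\Sigma|\le\ell^{O(1)}$ and $k\le\ell^{O(1)}$, for which the following can be computed in polynomial time:
\begin{itemize}
\item a set $X$ of \emph{positions}, including positions $x_1,\dots,x_n$;
\item given $i$ and a key $w$ for $i$, a word $\Enc(i,w)\in\Sigma^X$ whose symbol at $x_j$ is the $j$-th bit of $w$;
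\item for each \emph{assertion} $(x,\alpha)\in X\times\Sigma$, a non-empty set of \emph{tests}, where each test $v$ has queries $v[1],\dots,v[k]\in X$;
\item given $i$ and a test, a set of \emph{$i$-admissible answers} in $\Sigma^k$.
\end{itemize}
The positions, tests, and queries do not depend on $i$. For every index $i$ and assertion $(x,\alpha)$, the following hold.
\begin{enumerate}
\item[(a)] If $w$ is a key for $i$ and $\Enc(i,w)_x=\alpha$, then the answer $(\Enc(i,w)_{v[s]})_{s\in[k]}$ is $i$-admissible for every test $v$ of the assertion.
\item[(b)] Let $L(y)\subseteq\Sigma$, for $y\in X$, be lists of size at most $\ell$. Suppose that at least a quarter of the tests $v$ of the assertion have an $i$-admissible answer $a$ with $a_s\in L(v[s])$ for at least $5k/6$ values of $s$. Then a polynomial-time decoder, given $i$, the assertion, and the lists, finds a key $w$ for $i$ with $\Enc(i,w)_x=\alpha$.
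\end{enumerate}
\end{lemma}

The proof is deferred to Section~\ref{sec:code}. We set $h=\lfloor d/\log d\rfloor$ and apply the lemma with $\ell=200h$. The remaining parameters are
\[
\lambda=(h+1)2^d,\qquad H=\frac{h^d}{48\,(384|\Sigma|)^{h}},\qquad \gamma=2hk|\Sigma|,\qquad \mu=\gamma h2^d+k\lambda+1,
\]
\[
\rho=\left\lfloor\sqrt{H/(4\mu)}\right\rfloor,\qquad K=\lceil H\rceil+\rho\gamma(h+1)^d,\qquad \kappa=2K^6 .
\]
They depend only on $d$. The numbers $\lambda$ and $H$ will be the low and the high level of an amplifier. Since $|\Sigma|$ and $k$ are $h^{O(1)}$, and $h^h\le2^d$, we have $H/\mu\ge(d/\log d)^d\,2^{-O(d)}$. Thus, for an absolute constant $c>0$ and all large $d$,
\begin{equation}\label{eq:rho}
\rho\ge(cd/\log d)^{d/2}\ge1\qquad\text{and}\qquad K>H\ge4\rho^2\mu .
\end{equation}

We use three kinds of units. Each has a \emph{budget} $W>0$, which will bound the total weight of the probes aimed at it. The budgets are chosen last.

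\paragraph{Amplifiers.}
Fix an assertion, and let $V$ consist of $\ell$ copies of each of its tests. An amplifier for this assertion probes an \emph{input port} for every assertion in $X\times\Sigma$ and an \emph{admissibility port} for every pair of a test and an answer.

Its players are the sequences in $V^j$ for $j=1,\dots,h$, and $j$ is their \emph{depth}. For $\pi\in V^{j-1}$, the players $\pi v$ with $v\in V$ form a \emph{team} of depth $j$. The amplifier has a single port, which consists of the following sites.
\begin{itemize}
\item Each sequence in $V^h$ has a \emph{parking site} of mass $|V|^{-h}$.
\item Each team has its own \emph{arena}. Call $(v,s)\in V\times[k]$ an \emph{incidence at} position $v[s]$. Let $y$ be the position of a uniformly random incidence. Draw $h$ independent uniform incidences $(v_t,s_t)$ at $y$, and independently draw a uniform sequence $\alpha_1,\dots,\alpha_h$ of distinct symbols. The arena has a site for each possible outcome $(v_t,s_t,\alpha_t)_{t\in[h]}$. For a team of depth $j$, the mass of this site is $|V|^{1-j}$ times its probability.
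\end{itemize}
The total mass is $h+1$. A player $\pi v$ of depth $j$ has probe weight $\omega=W/(\gamma|V|^j)$. She owns a probe to the input port $(v[s],\beta)$ for each $s\in[k]$ and $\beta\in\Sigma$, and a probe to the admissibility port of $(v,a)$ for each $a\in\Sigma^k$. She has the following strategies.
\begin{itemize}
\item She can \emph{park}. She then occupies the parking sites of all sequences with prefix $\pi v$ and pays the fee $2\rho\mu\omega$.
\item She can \emph{answer} $a\in\Sigma^k$. She then occupies the sites of her team's arena for which $v_t=v$ and $\alpha_t=a_{s_t}$ for some $t$. She uses the $k$ probes to the input ports $(v[s],a_s)$ and the probe to the admissibility port of $(v,a)$.
\end{itemize}
Her parking sites have total mass $|V|^{-j}$. Each $v_t$ is uniform in $V$, so the sites of any answer have total mass at most $h|V|^{-j}$.

\paragraph{Gates.}
A gate has a threshold $\theta\ge K$, one or two input ports, $\kappa$ players, and an output port that consists of one site of mass $1$. Let $\omega=(\kappa+1)^dW$. Each player either pays the fee $\theta\omega$, or occupies the site and probes every input with weight $\omega$.

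We call a port \emph{true} if its level is $1$ and \emph{false} if its level is at least $K^6$. A port may be neither. A gate with threshold $2K$ will act as NAND, and we build NOT, AND, and OR from such gates in the usual way. An extra unit with one site of mass $1$ and no players provides a port that is always true.

A \emph{wire} is a pair of ports numbered $0$ and $1$. It is \emph{consistent} if at least one of them is false. A consistent wire \emph{indicates} the bit $\alpha$ if port $\alpha$ is not false, and it is \emph{clean} if that port is true. We use the same terms for tuples of wires.

The \emph{module} for a Boolean circuit $F$ takes a wire for each input of $F$ and has one output port. To build it, rewrite $F$ as a monotone circuit in the literals, which increases its size by a constant factor. Use ports $1$ and $0$ of a wire for the positive and the negative literal. Finally, take the AND of the result and, for every input wire, the OR of its two ports.

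\paragraph{Readers.}
A reader has two input ports and two output ports, both pairs numbered $0$ and $1$. Each output port is one site of mass $1$. Each of the reader's $\kappa$ players chooses a bit $\alpha$, probes input $\alpha$ with weight $(\kappa+1)^dW$, and occupies the site of output $1-\alpha$.

For $\tau\in\{1,2,3\}$, we pass each output port through a gate of threshold $K^{2\tau-1}$ followed by a NOT. The resulting wire is \emph{view $\tau$} of the reader.

\paragraph{The network.}
There are $n$ \emph{registers}. Register $b$ has $T$ \emph{stages}, where $T$ is specified below, and each stage has one amplifier per assertion. For $t>1$, the ports of stage $t-1$ are the input ports of stage $t$. The register also has $n$ readers. The inputs of reader $j$ are the amplifiers for $(x_j,0)$ and $(x_j,1)$ in stage $T$. View $\tau$ of the register is the tuple of views $\tau$ of its readers.

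Register $b$ has a \emph{counter wire} $\sigma_b$. Given the bits on $\sigma_1,\dots,\sigma_{b-1}$, let $i_b$ be the index with binary expansion $\sigma_1\cdots\sigma_{b-1}10\cdots0$. The purpose of the register is to hold a key for $i_b$. Each module below takes $\sigma_1,\dots,\sigma_{b-1}$ and at most one view of a register as its inputs.
\begin{itemize}
\item Port $1$ of $\sigma_b$ is the module for ``view $1$ of register $b$ is a key for $i_b$''. Port $0$ is the NOT of the module for ``view $2$ of register $b$ is a key for $i_b$''.
\item The admissibility port of $(v,a)$ is the module for ``$a$ is $i_b$-admissible for $v$''. It is shared by all stages of the register.
\item The register has $n+2$ \emph{candidates}: its own view $3$, the string $\nxt(i_b-1,w_0)$, and, for every register, $\nxt(i_b-1,\cdot)$ applied to its view $3$. The input port $(x,\alpha)$ of stage $1$ is the OR, over all candidates $w$, of the modules for ``$w$ is a key for $i_b$ and $\Enc(i_b,w)_x=\alpha$''.
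\end{itemize}
The gates form an acyclic network. Their number $g$ is polynomial and does not depend on $T$.

\paragraph{Budgets.}
Set
\[
M=2\kappa(\kappa+1)^d,\qquad \Gamma=3n^2M^{g+1}|\Sigma|^k,\qquad T=\lceil(n+1)\log\Gamma\rceil .
\]
Each reader of register $b$ has budget $\Gamma^{-b}$. The budget of an amplifier or gate is the total weight of the probes aimed at it, plus a small $\varepsilon>0$ that is fixed in Lemma~\ref{lem:budget}. This definition is not circular. We first determine the budgets of the amplifiers from stage $T$ down to stage $1$, and then those of the gates in reverse topological order.

We can now state the main result.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for every sufficiently large fixed $d$, computing a $(cd/\log d)^{d/2}$-approximate pure Nash equilibrium of an unweighted congestion game is UEOPL-hard, even if all latencies have the form $a_ex^d$ with $a_e>0$ and the number of strategies per player is bounded by a function of $d$.
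\end{theorem}

\section{Properties of amplifiers}\label{sec:amp}
Throughout this section, we fix a $\rho$-approximate equilibrium. An amplifier is \emph{set to $i$} if its admissibility ports are true for the $i$-admissible answers and false for all others. The first lemma shows that a level below $H$ reveals a key, whatever the input ports are.

\begin{lemma}\label{lem:sound}
Suppose that an amplifier for $(x,\alpha)$ is set to $i$ and has level below $H$. Then a key $w$ for $i$ with $\Enc(i,w)_x=\alpha$ can be computed from the state in polynomial time.
\end{lemma}

\begin{proof}
A parking site has at most $h$ occupants. By Claim~\ref{cl:cost} and~\eqref{eq:rho}, parking costs a player of probe weight $\omega$ at most $(2\rho\mu+\gamma(h+1)^d)\,\omega<K\omega/\rho$. An inadmissible answer costs at least $K^6\omega$. Hence all answers in the state are $i$-admissible.

Call a team \emph{active} if at least half of its members answer. Consider an active team. If its member $v$ answers $a$, we say that the incidence $(v,s)$ \emph{carries} the symbol $a_s$. Let $L(y)$ consist of the symbols that are carried by at least a $1/\ell$ fraction of all incidences at $y$, and let it be empty if there are no incidences at $y$. We run the decoder of Lemma~\ref{lem:code}(b) on these lists, for every active team. Assuming that it always fails, we show that the level is at least $H$.

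Fix an active team, and call an incidence at $y$ \emph{rare} if it carries a symbol outside $L(y)$. Since the decoder fails, more than a quarter of the members have more than $k/6$ rare incidences each. So more than $1/24$ of all incidences are rare. In the experiment that defines the arena, with probability at least $1/48$, at least $1/48$ of the incidences at $y$ are therefore rare.

Condition on such a position $y$. A symbol outside $L(y)$ is carried by less than a $1/\ell$ fraction of the incidences at $y$. Each member owns at most a $1/\ell$ fraction of them, because every test has $\ell$ copies. Thus, given that the incidences drawn so far are rare, the next one is rare and has a new member and a new symbol with probability at least
\[
\frac1{48}-\frac{2h}{\ell}\ge\frac1{96}.
\]
If this happens in all $h$ draws, the sequence $\alpha_1,\dots,\alpha_h$ equals the sequence of carried symbols with probability at least $|\Sigma|^{-h}$, and then the site has $h$ occupants. So the sites with $h$ occupants make up at least a $\frac1{48}(96|\Sigma|)^{-h}$ fraction of the mass of every active team's arena.

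Let $p_j$ be the fraction of sequences in $V^j$ all of whose non-empty prefixes park, with $p_0=1$. If $p_h\ge4^{-h}$, then the parking sites with $h$ occupants have mass at least $4^{-h}$. Otherwise, take the first $j$ with $p_j<4^{-j}$, and let $f$ be the fraction of teams of depth $j$ that are active. In an inactive team, more than half of the members park. Hence $p_j\ge(p_{j-1}-f)/2$, and
\[
f\ge p_{j-1}-2p_j>4^{1-j}-2\cdot4^{-j}>4^{-h}.
\]
The arenas of depth $j$ have equal masses, which sum to $1$. In both cases, the sites with $h$ occupants thus have mass at least $\frac1{48}(384|\Sigma|)^{-h}$, and the level is at least $H$.
\end{proof}

A family of ports indexed by the assertions \emph{displays} a word $z\in\Sigma^X$ if port $(y,\beta)$ has level at most $\lambda$ when $z_y=\beta$, and level at least $H$ otherwise. The second lemma shows that an amplifier cannot be obstructed when a proof of its assertion is displayed.

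\begin{lemma}\label{lem:clear}
Let $w$ be a key for $i$ with $\Enc(i,w)_x=\alpha$. Suppose that an amplifier for $(x,\alpha)$ is set to $i$ and that its input ports display $\Enc(i,w)$. Then its level is at most $\lambda$.
\end{lemma}

\begin{proof}
Call a player \emph{honest} if she answers according to $\Enc(i,w)$. This answer is admissible by Lemma~\ref{lem:code}(a). Two honest players never share a site, because the incidences of an arena site are at the same position and its symbols are distinct. For a player with probe weight $\omega$, Claim~\ref{cl:cost} gives three bounds.
\begin{enumerate}
\item[(i)] Every answer other than the honest one costs at least $H\omega$.
\item[(ii)] Parking costs at least $2\rho\mu\omega$. If nobody else occupies her parking sites, it costs at most $(2\rho\mu+\gamma2^d)\,\omega\le3\rho\mu\omega$.
\item[(iii)] If each of her teammates parks or is honest, the honest answer costs at most $(\gamma h2^d+k\lambda+1)\,\omega=\mu\omega$.
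\end{enumerate}

We prove the following by downward induction on $j=h,\dots,0$: \emph{if $\pi\in V^j$ and no non-empty prefix of $\pi$ (including $\pi$) parks, then every player that properly extends $\pi$ is honest.} For $j=h$ there is nothing to prove, so let $j<h$.

Suppose that a player $\pi v$ gives an answer other than the honest one. She does not park, so by induction all players that properly extend $\pi v$ are honest. Only these players and the prefixes of $\pi$ could occupy her parking sites, and none of them parks. By (i), (ii), and $H\ge4\rho^2\mu$, parking is a $\rho$-move for her, a contradiction.

Hence every member of the team below $\pi$ parks or is honest. By (ii) and (iii), a parked member would have a $\rho$-move to her honest answer. So the whole team is honest. Applying the induction hypothesis to each of its members completes the step.

For $j=0$, we obtain that all players are honest. Every site then has at most one occupant, and the level is at most $(h+1)2^d=\lambda$.
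\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Amplifiers and gates respect their budgets by definition. We first verify that readers do too. This is where the gain of the amplifiers is used.

\begin{lemma}\label{lem:budget}
One can compute $\varepsilon>0$ such that the total weight of the probes aimed at each reader is at most its budget, and the game can be constructed in polynomial time.
\end{lemma}

\begin{proof}
First evaluate the weights for $\varepsilon=0$. A gate or reader of budget $W$ owns probes of total weight at most $MW$. An amplifier of budget $W$ aims a total weight of $hk|\Sigma|W/\gamma=W/2$ at its input ports, and at most $|\Sigma|^kW/2$ at its admissibility ports. So the total budget of stage $t$ of register $b$ is at most $2^{t-T}nM\Gamma^{-b}$. Consequently, register $b$ aims a weight of at most $|\Sigma|^knM\Gamma^{-b}$ at its admissibility ports, and at most $2^{-T}nM$ at the input ports of its first stage.

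Weight propagates linearly through the gates towards the readers. It passes at most $g$ gates and is multiplied by at most $M$ at each. The admissibility ports of a register depend only on readers of earlier registers. Therefore a reader of register $b$ receives a weight of at most
\[
n^2M^{g+1}\left(|\Sigma|^k\Gamma^{-b-1}+2^{-T}\right)\le\tfrac13\Gamma^{-b}+\tfrac13\Gamma^{-n}\le\tfrac23\Gamma^{-b}.
\]

The numbers $g$ and $T$ are polynomial. Since $h$ is fixed, so are the numbers of players, sites, and probes. Every weight is an affine function of $\varepsilon$ whose coefficients have polynomial bit length. Hence we can compute an $\varepsilon>0$ of polynomial bit length that adds at most $\frac13\Gamma^{-n}$ to the weight received by each reader.
\end{proof}

From now on, we fix a $\rho$-approximate equilibrium. The next claim collects the logical properties of gates and readers.

\begin{claim}\label{cl:logic}
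\begin{enumerate}
\item[(a)] NOT maps true to false and false to true. AND is true if all its inputs are true, and false if some input is false. OR is true if some input is true, and false if all its inputs are false.
\item[(b)] Consider the module for $F$ on consistent wires. If they are clean and their bits satisfy $F$, its output is true. If its output is not false, then all the wires indicate bits, and these bits satisfy $F$.
\item[(c)] All views are consistent. If view $\tau\le2$ of a reader indicates $\alpha$, then view $\tau+1$ is clean and indicates $\alpha$.
\item[(d)] If input $\alpha$ of a reader has level at most $\lambda$ and the other input has level at least $H$, then all its views are clean and indicate $\alpha$.
\end{enumerate}
\end{claim}

When $\sigma_1,\dots,\sigma_{b-1}$ are clean, we call a candidate of register $b$ \emph{clean} if it is computed from $w_0$ or from a clean view.

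\begin{lemma}\label{lem:pipe}
Suppose that $\sigma_1,\dots,\sigma_{b-1}$ are clean and that some clean candidate $w$ of register $b$ is a key for $i_b$. Then either a second key for $i_b$ can be computed in polynomial time, or all views of register $b$ are clean and indicate $w$.
\end{lemma}

\begin{proof}
By Claim~\ref{cl:logic}(b), all amplifiers of the register are set to $i_b$. Evaluate every candidate that is computed from $w_0$ or from a view that indicates a string. If one of them is a key for $i_b$ other than $w$, we are done. Otherwise, by Claim~\ref{cl:logic}(a)--(c), the input port $(x,\alpha)$ of stage $1$ is true if $\Enc(i_b,w)_x=\alpha$ and false if not. Since $1\le\lambda$ and $K^6\ge H$, these ports display $\Enc(i_b,w)$.

Suppose that the input ports of some stage display $\Enc(i_b,w)$, and consider its amplifier for $(x,\alpha)$. If $\Enc(i_b,w)_x=\alpha$, its level is at most $\lambda$ by Lemma~\ref{lem:clear}. If $\Enc(i_b,w)_x\ne\alpha$ and its level is below $H$, Lemma~\ref{lem:sound} yields a key $w'$ for $i_b$ with $\Enc(i_b,w')_x=\alpha$, and so $w'\ne w$. Unless we find a second key, the stage thus displays $\Enc(i_b,w)$ as well. By induction, this holds for stage $T$, and Claim~\ref{cl:logic}(d) completes the proof.
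\end{proof}

\begin{lemma}\label{lem:decode}
A solution of the \Line{} instance can be computed from the equilibrium in polynomial time.
\end{lemma}

\begin{proof}
Two keys for one index form a solution, so we may assume that the first alternative of Lemma~\ref{lem:pipe} never occurs. We show by induction on $b$ that $\sigma_b$ is clean and that, if it indicates $1$, all views of register $b$ are clean and indicate a key for $i_b$. Assume that $\sigma_1,\dots,\sigma_{b-1}$ are clean. Let $F_1$ and $F_2$ be the modules on views $1$ and $2$ in the definition of $\sigma_b$. We use Claim~\ref{cl:logic} in both of the following cases.

Suppose that $F_2$ is false. Then port $0$ of $\sigma_b$ is true. If $F_1$ were not false, view $1$ would indicate a key for $i_b$, view $2$ would be clean with that key, and $F_2$ would be true. So $F_1$ is false, and $\sigma_b$ is clean with bit $0$.

Suppose that $F_2$ is not false. Then view $2$ indicates a key $w$ for $i_b$, and view $3$ is a clean candidate equal to $w$. By Lemma~\ref{lem:pipe}, all views are clean and indicate $w$. Both modules are therefore true, and $\sigma_b$ is clean with bit $1$. This completes the induction.

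Let $i$ be the index with binary expansion $\sigma_1\cdots\sigma_n$. If $i=0$, put $w=w_0$. Otherwise $i=i_{b'}$, where $b'$ is the position of the last $1$, and we let $w$ be the string on view $3$ of register $b'$. In both cases, $w$ is a key for $i$. If $i=2^n-1$, it is a solution.

Otherwise, let $b$ be the position of the last $0$. Then $i_b=i+1$, and $\nxt(i,w)$ is a clean candidate of register $b$. If it were a key for $i+1$, Lemma~\ref{lem:pipe} would make port $1$ of $\sigma_b$ true, contrary to the choice of $b$. Hence $(i,w)$ is a solution.
\end{proof}

By~\eqref{eq:rho}, every $(cd/\log d)^{d/2}$-approximate equilibrium is a $\rho$-approximate equilibrium. Each player has at most $|\Sigma|^k+1$ strategies. Theorem~\ref{thm:main} now follows from Claim~\ref{cl:line} and Lemmas~\ref{lem:budget} and~\ref{lem:decode}.

\section{Properties of the encoding}\label{sec:code}
This section proves Lemma~\ref{lem:code}. It does not involve the game, and it reuses some letters. All fields have prime order, and degree means total degree. We repeatedly use the fact that distinct polynomials of degree at most $r$ agree on at most an $r/|\F|$ fraction of the points.

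\subsection{A low-degree test}
A \emph{random frame through} $y_1,\dots,y_c\in\F^m$ is the linear map $U:\F^{c+5}\to\F^m$ that sends the unit vectors to $y_1,\dots,y_c$ and to five independent uniform points. The next lemma is a variant of the low-error tests of~\cite{RS97,AS03}. We derive it, using the decoder of~\cite{STV01}, from two published facts.
\begin{itemize}
\item (Sudan~\cite{S97}.) Given a function $\F\to\F$, the polynomials of degree at most $r$ that agree with it on at least a $2\sqrt{r/|\F|}$ fraction of the points can be listed in time $|\F|^{O(1)}$.
\item (Rubinfeld and Sudan~\cite{RS96}.) Let $|\F|>2r+1$. The \emph{failure rate} of $g:\F^m\to\F$ is the fraction of pairs $(x,x')$ with $\sum_{j=0}^{r+1}(-1)^j\binom{r+1}{j}g(x+jx')\ne0$. It is zero for polynomials of degree at most $r$. If it is $\epsilon\le1/(2(r+2)^2)$, then $g$ is within relative distance $2\epsilon$ of such a polynomial, which can be computed by majority votes in time $|\F|^{O(m)}$.
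\end{itemize}

\begin{lemma}\label{lem:ldt}
There is an absolute constant $C_0$ with the following property. Let $r\ge1$, $0<\eta\le1/2$, and $|\F|\ge(r/\eta)^{C_0}$. Given $f:\F^m\to\F$, one can compute in time $|\F|^{O(m)}$ a list $\cL$ of at most $4/\eta$ polynomials of degree at most $r$ such that, for all $y_1,\dots,y_c$, a random frame $U$ through these points satisfies the following with probability at least $1-\eta$. Every polynomial $G$ of degree at most $r$ that agrees with $f\circ U$ on at least an $\eta$ fraction of the points equals $P\circ U$ for some $P\in\cL$.
\end{lemma}

\begin{proof}
Put $q=|\F|$ and $\delta=\eta/(10(r+3)^3)$. A polynomial of degree at most $r$ \emph{fits} a function if they agree on at least an $\eta/2$ fraction of the points. If $s$ polynomials fit a function, inclusion--exclusion gives $s\eta/2-\binom s2r/q\le1$. This fails for $s=\lfloor4/\eta\rfloor+1$, so at most $4/\eta$ polynomials fit any function.

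For $z,x\in\F^m$, take the first univariate polynomial $p$ that fits $t\mapsto f(z+t(x-z))$ and has $p(0)=f(z)$, and set $g_z(x)=p(1)$. If there is none, set $g_z(x)=0$. Let $P_z$ be the polynomial given by the Rubinfeld--Sudan theorem for $g_z$, or $0$ if the failure rate is too large. The list $\cL$ consists of those $P_z$ that fit $f$. It can be computed in the stated time.

Take five independent uniform points of $\F^{c+5}$. Except with probability $O(1/q)$, their last five coordinates form an invertible matrix, and then their images under $U$ are independent and uniform. Consequently, for every function $\psi$ with values in $[0,1]$, expanding the square gives
\begin{equation}\label{eq:sample}
\mathbb E_{U,\zeta}\Bigl[\bigl(\mathbb E_{\xi,\xi'}\,\psi(U\zeta,U\xi,U\xi')-\mathbb E_{x,x'}\,\psi(U\zeta,x,x')\bigr)^2\Bigr]=O(1/q).
\end{equation}
For $z=U\zeta$, consider the failure rate of $g_z$, the distance between $g_z$ and $P_z$, and the distance between $P_z$ and $f$. Call $\zeta$ \emph{typical} for $U$ if each of these changes by at most $\delta$ when the functions are composed with $U$. By~\eqref{eq:sample}, a random pair $(U,\zeta)$ is atypical with probability $O(1/(\delta^2q))<\eta^2/2$. So, with probability at least $1-\eta$ over $U$, less than an $\eta/2$ fraction of the points are atypical. Fix such a frame $U$, and let $G$ agree with $f\circ U$ on a set $A$ of density at least $\eta$.

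Call a pair $(\zeta,\xi)$ \emph{bad} if less than an $\eta/2$ fraction of the line $t\mapsto\zeta+t(\xi-\zeta)$ lies in $A$, or if two distinct polynomials that fit $f\circ U$ on this line coincide at $t=0$. For a uniform pair, the points of the line are pairwise independent, so the first event has probability $O(1/(\eta^2q))$ by Chebyshev's inequality. The distribution of the line is invariant under shifts of $t$, so the second event has probability at most $(4/\eta)^2r/q$. The sum is below $\delta\eta/2$. Thus less than an $\eta/2$ fraction of the points $\zeta$ form a bad pair with more than a $\delta$ fraction of the points $\xi$. Choose a typical $\zeta\in A$ that is not one of them, and put $z=U\zeta$.

If $(\zeta,\xi)$ is not bad, the restriction of $G$ to the line is the only fitting polynomial with value $f(z)$ at $0$, and hence $g_z(U\xi)=G(\xi)$. So $g_z\circ U$ is within distance $\delta$ of $G$, and its failure rate is at most $(r+2)\delta$. By typicality, the failure rate of $g_z$ is at most $(r+3)\delta$, and so $g_z$ is within distance $2(r+3)\delta$ of $P_z$. By typicality again, $G$ is within distance $(2r+8)\delta<1/2$ of $P_z\circ U$, which forces $G=P_z\circ U$. A last use of typicality shows that $P_z$ agrees with $f$ on at least an $\eta-\delta$ fraction of the points. Hence $P_z\in\cL$.
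\end{proof}

\subsection{Encoding solutions by polynomials}
Let $J=\{0,\dots,m-1\}^t$. A \emph{quadratic system} $Q$ has unknowns $(z_j)_{j\in J}$ and equations
\[
z_{\mathbf 0}=1,\qquad \sum_{j,j'\in J}Q_{ljj'}\,z_jz_{j'}=0\quad(l\in J).
\]
Over any field, a Boolean circuit gives such a system whenever $|J|$ is at least a suitable constant times its size. We use one unknown per input and gate. We impose $z^2=z$ on inputs, $z=1-z'z''$ on NAND gates, $z=1$ on the output, and $z=0$ on unused unknowns, and we homogenize with $z_{\mathbf 0}$. The solutions correspond bijectively to the accepted inputs.

A \emph{scheme} of degree $r$ and dimension $D$ assigns to each solution $z$ a polynomial $P_z$ of degree at most $r$ on $\F^D$, such that each $z_j$ is the value of $P_z$ at a fixed point. The scheme also has $|\F|^{O(D)}$ \emph{checks}. A check specifies points $y_1,\dots,y_8$ that do not depend on $Q$, and a condition on the eight-variable polynomial $P(\xi_1y_1+\dots+\xi_8y_8)$. Every $P_z$ must pass all checks. Every other polynomial of degree at most $r$ must pass at most a $5r/|\F|$ fraction of them. Polynomials and checks must be computable in time $|\F|^{O(D)}$.

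\begin{lemma}\label{lem:scheme}
The following schemes exist whenever $|\F|$ exceeds their degree.
\begin{enumerate}
\item[(a)] A scheme of degree $13tm$ and dimension $3t+1$, in which the condition of each check has a Boolean circuit of size $|\F|^{O(1)}$.
\item[(b)] A scheme of degree $t$ and dimension $t(m+m^5)$. For every \emph{row} $j\in\{0,\dots,m-1\}^{t-1}$ and every $u\in\F^m$, the sum $\sum_su_sz_{(j,s)}$ is the value of $P_z$ at a point that depends only on $j$ and $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both parts, we characterize the polynomials $P_z$ among those of degree at most $r$ by polynomial identities of degree at most $5r$. A check evaluates all the identities at one uniformly random assignment of their variables. This gives the required bound.

(a) Let $\chi_0,\dots,\chi_{m-1}$ be the Lagrange basis on $\{0,\dots,m-1\}$, and put $\chi_j(a)=\prod_s\chi_{j_s}(a_s)$ for $j\in J$. Write $x=(a,b,c)\in(\F^t)^3$ and $\widehat Q(x)=\sum_{l,j,j'}Q_{ljj'}\chi_l(a)\chi_j(b)\chi_{j'}(c)$. Given $z$, let $A_0(x)=\sum_jz_j\chi_j(a)$ and
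\begin{equation}\label{eq:F}
F_0(x)=\widehat Q(x)\,A_0(b,0,0)\,A_0(c,0,0).
\end{equation}
For $Y\in\{A,F\}$ and $s=1,\dots,3t$, define
\begin{equation}\label{eq:rec}
Y_s(x_2,\dots,x_{3t},x_1)=\sum_{u=0}^{m-1}\beta_{s,u}(x_1)\,Y_{s-1}(u,x_2,\dots,x_{3t}),
\end{equation}
where $\beta_{s,u}=\chi_u$ for $s\le t$ and $\beta_{s,u}=1$ otherwise. Each step processes one variable and moves it to the end, so $Y_{3t}(x)=\sum_{l,j,j'}\chi_l(a)Y_0(l,j,j')$. Hence
\begin{equation}\label{eq:end}
A_{3t}=m^{2t}A_0,\qquad F_{3t}=0,\qquad A_0(0)=1 .
\end{equation}
Let $P_z(x_0,x)$ be the polynomial of degree at most $6t+1$ in $x_0$ whose restrictions to $x_0=0,\dots,6t+1$ are $A_0,\dots,A_{3t},F_0,\dots,F_{3t}$. Its degree is at most $6tm+6t+1\le r$.

Conversely, suppose that the restrictions of $P$ satisfy \eqref{eq:F}--\eqref{eq:end}, and that the coefficients of all powers of $x_0$ above $6t+1$ vanish as polynomials in $x$. Since $m\ne0$ in $\F$, the first identity in~\eqref{eq:end} forces $A_0=\sum_jz_j\chi_j(a)$ for some $z$. The other two show that $z$ is a solution. The remaining restrictions are determined by $A_0$, so $P=P_z$.

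At a given $x$, these identities involve $P$ only on the span of six points: the unit vectors of $x_0$ and $x_1$, and the points $(0,x)$, $(0,x_2,\dots,x_{3t},x_1)$, $(0,b,0,0)$, and $(0,c,0,0)$. With $x$ and $\widehat Q(x)$ hard-wired, the condition has a circuit of size $|\F|^{O(1)}$.

(b) For $u\in(\F^m)^t$ and $v\in(\F^{m^5})^t$, let $P_z(u,v)=A(u)+B(v)$, where
\[
A(u)=\sum_{j\in J}z_j\prod_{s=1}^tu_s(j_s),\qquad
B(v)=\sum_{l,j,j',o,o'\in J}Q_{ljj'}\,z_oz_{o'}\prod_{s=1}^tv_s(l_s,j_s,j'_s,o_s,o'_s).
\]
For an arbitrary $P$, put $A=P(\cdot,0)$ and $B=P(0,\cdot)$. The first identity, in additional scalar variables $\phi_s$ and $\psi_s$, is
\[
P(\phi_1u_1,\dots,\phi_tu_t,\psi_1v_1,\dots,\psi_tv_t)=\phi_1\cdots\phi_t\,A(u)+\psi_1\cdots\psi_t\,B(v).
\]
Comparing monomials shows that it holds exactly when $P=A+B$ and both $A$ and $B$ are linear in each of their $t$ vector arguments. Let $z$ be the coefficient vector of $A$.

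For $a,b,c,b',c'\in(\F^m)^t$, take tensor products separately in each of the $t$ components, and put $\widetilde Q(a,b,c)=\sum_{l,j,j'}Q_{ljj'}\prod_sa_s(l_s)b_s(j_s)c_s(j'_s)$. The second identity is
\[
B(a\otimes b\otimes c\otimes b'\otimes c')=\widetilde Q(a,b,c)\,A(b')\,A(c').
\]
It says that the coefficients of $B$ are $Q_{ljj'}z_oz_{o'}$. Let each component of $\Delta\in(\F^{m^4})^t$ be the indicator vector of the quadruples whose first two entries equal their last two, in order. The identities $B(a\otimes\Delta)=0$ and $A(e_0,\dots,e_0)=1$, where $e_0,\dots,e_{m-1}$ are the unit vectors, now say that $z$ is a solution.

These four identities have degree at most $5t$ and evaluate $P$ at eight points in total. The sum associated with a row $j$ and a vector $u\in\F^m$ is $A(e_{j_1},\dots,e_{j_{t-1}},u)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:code}}
We encode a key with scheme (a), and then encode small restrictions of the resulting polynomial with scheme (b). Let $C_1$ be a sufficiently large absolute constant, depending only on $C_0$.

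\paragraph{The outer encoding.}
Convert $R(i,\cdot)$ into a quadratic system in which the bits of the key are at unknowns that do not depend on $i$. Let $N$ bound the size of the instance and the numbers of unknowns and equations. By padding, we may assume that $N$ is large and $\log N\ge\ell$. Apply Lemma~\ref{lem:scheme}(a) with $m=\lceil\log N\rceil$ and $t=\lceil\log N/\log m\rceil$. Its degree is $r=13tm$, and we use a prime $p$ between $(r\ell)^{C_1}$ and $2(r\ell)^{C_1}$. Then $p=(\log N)^{O(1)}$, and the space $\F_p^{3t+1}$ has $N^{O(1)}$ points.

A \emph{block} $B=(y,\theta)$ consists of an \emph{anchor} $y\in\F_p^{3t+1}$ and a \emph{seed} $\theta$, which is a check together with five further points. The eight points of the check, the anchor, and the five further points define a frame $U_B:\F_p^{14}\to\F_p^{3t+1}$. Let $e$ be the ninth unit vector, so that $U_Be=y$. For a given index $i$, a \emph{content} of $B$ is a polynomial $G$ of degree at most $r$ on $\F_p^{14}$ whose restriction to the first eight coordinates passes the check.

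\paragraph{The inner encoding.}
For each $i$ and $B$, take a circuit that accepts exactly the standard binary representations of the contents $G$ of $B$, and that also computes the bits of $G(\xi)$ for every $\xi\in\F_p^{14}$. Its size is $p^{O(1)}=(\log N)^{O(1)}$. Its quadratic system can therefore be indexed by $\{0,\dots,m'-1\}^{t'}$, where $m'=\lceil(\log N)^{1/5}\rceil$ and $t'$ is an absolute constant. Since $m'\ge\log p$ for large $N$, we can reserve a fixed row for the bits of each $G(\xi)$, padded with zeros.

Apply Lemma~\ref{lem:scheme}(b) over $\F_q$, where $q$ is a prime between $(t'\ell)^{C_1}$ and $2(t'\ell)^{C_1}$. Each content $G$ of $B$ gets a polynomial $\Pi_{B,G}$ of degree at most $t'$ on an \emph{inner space} of $q^{O(\log N)}$ points. This number is polynomial for fixed $\ell$. For each $\xi$ and each $u\in\F_q^{m'}$, there is an inner point $[\xi,u]$ at which $\Pi_{B,G}$ equals the inner product of $u$ with the bits of $G(\xi)$.

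Let $\Sigma=\F_q$, and let $X$ consist of all pairs of a block and an inner point. If $P$ is the outer polynomial of a key $w$ for $i$, the part of $\Enc(i,w)$ that belongs to block $B$ is the table of $\Pi_{B,P\circ U_B}$. The $j$-th bit of $w$ is the value of $P$ at a fixed point. We obtain $x_j$ by taking a block with this anchor and the inner point that selects the lowest bit of $G(e)$.

\paragraph{The tests.}
Consider the assertion $((B_0,y^*),\alpha)$. Its tests are the outcomes of the following uniform choices.
\begin{enumerate}
\item Choose $\xi_0,\xi_1\in\F_p^{14}$ and seeds $\theta_1,\theta_2$. Put $B_1=(U_{B_0}\xi_0,\theta_1)$ and $B_2=(U_{B_1}\xi_1,\theta_2)$.
\item Choose $u\in\F_q^{m'}$.
\item For $j=0,1,2$, choose an inner check and a random frame $U'_j$ through its eight points and two additional points. The additional points are $y^*$ and $[\xi_0,u]$ for $j=0$, they are $[e,u]$ and $[\xi_1,u]$ for $j=1$, and they are $[e,u]$ and $0$ for $j=2$.
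\end{enumerate}
The queries are the positions $(B_j,U'_j\zeta)$ for $j\in\{0,1,2\}$ and $\zeta\in\F_q^{15}$. Thus $k=3q^{15}$, and the queries do not depend on $i$.

An answer is a triple of functions $a_j:\F_q^{15}\to\F_q$. Write $a_j'$ and $a_j''$ for the values of $a_j$ at the unit vectors of the two additional points. The answer is $i$-admissible if each $a_j$ has degree at most $t'$ and passes its inner check for $i$ and $B_j$, and
\begin{equation}\label{eq:link}
a_0'=\alpha,\qquad a_0''=a_1',\qquad a_1''=a_2'.
\end{equation}
All these objects can be computed in polynomial time. Property (a) holds because $U_{B_j}\xi_j=U_{B_{j+1}}e$ for $j=0,1$.

\paragraph{Decoding the inner encoding.}
Assume the hypothesis of property (b). For each block $B$, cover its lists by $\ell$ functions on the inner space, and apply Lemma~\ref{lem:ldt} to each of them with $\eta_1=1/(100\ell)$. Together, the resulting lists form a set $\cL_B$ of at most $s=400\ell^2$ polynomials. Let $\cG_B$ be the set of contents $G$ with $\Pi_{B,G}\in\cL_B$. It has size at most $s$, and we compute it by reading the bits off each polynomial and re-encoding them.

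With probability at least $1/4$, a random test has an admissible answer with at most $k/6=q^{15}/2$ symbols outside the lists. Each $a_j$ then agrees with one of the $\ell$ functions of $B_j$, composed with $U'_j$, on at least a $1/(2\ell)\ge\eta_1$ fraction of the points. We discard the tests in which one of the following happens.
\begin{itemize}
\item The conclusion of Lemma~\ref{lem:ldt} fails for one of these $3\ell$ functions. This has probability at most $0.03$.
\item For some $j$, a polynomial in $\cL_{B_j}$ that encodes no content passes the inner check. This has probability at most $15st'/q\le0.01$.
\item For some $j\in\{0,1\}$, $G\in\cG_{B_j}$, and $G'\in\cG_{B_{j+1}}$, the values $G(\xi_j)$ and $G'(e)$ differ, but their bit vectors have the same inner product with $u$. This has probability at most $2s^2/q\le0.01$.
\end{itemize}
In the remaining tests, $a_j=\Pi_{B_j,G_j}\circ U'_j$ for some $G_j\in\cG_{B_j}$. By~\eqref{eq:link}, with probability at least $0.2$ over the choices in step~1, there are $G_j\in\cG_{B_j}$ such that
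\begin{equation}\label{eq:chain}
\Pi_{B_0,G_0}(y^*)=\alpha,\qquad G_0(\xi_0)=G_1(e),\qquad G_1(\xi_1)=G_2(e).
\end{equation}

\paragraph{Decoding the outer encoding.}
Fix $\theta_2$ so that~\eqref{eq:chain} still has probability at least $0.2$. Choose functions $f_1,\dots,f_s:\F_p^{3t+1}\to\F_p$ whose values at each $y$ include $G(e)$ for all $G\in\cG_{(y,\theta_2)}$. Apply Lemma~\ref{lem:ldt} to each of them with $\eta_2=1/(100s^2)$, and let $\cL$ be the union of the lists, so that $|\cL|\le400s^3$. Each of the following events has probability at most $0.01$.
\begin{itemize}
\item Some $G\in\cG_{B_1}$ and some $f_j\circ U_{B_1}$ agree on less than an $\eta_2$ fraction of the points, yet agree at $\xi_1$. The probability is at most $s^2\eta_2$.
\item The conclusion of Lemma~\ref{lem:ldt} fails for $U_{B_1}$ and some $f_j$. The probability is at most $s\eta_2$.
\item Some $P\in\cL$ that is not the outer polynomial of a key for $i$ passes the check of $B_1$. The probability is at most $5r|\cL|/p$.
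\item Some $G\in\cG_{B_0}$ and some $P\circ U_{B_0}$ with $P\in\cL$ are different polynomials, yet agree at $\xi_0$. The probability is at most $sr|\cL|/p$.
\end{itemize}
So some outcome satisfies~\eqref{eq:chain} and avoids all four events. Since $G_2(e)=f_j(U_{B_1}\xi_1)$ for some $j$, avoiding the first two gives $G_1=P\circ U_{B_1}$ for some $P\in\cL$. Since $G_1$ is a content, avoiding the third shows that $P$ is the outer polynomial of a key $w$ for $i$. Finally, $G_0(\xi_0)=G_1(e)=P(U_{B_0}\xi_0)$, and avoiding the fourth gives $G_0=P\circ U_{B_0}$. The first equation in~\eqref{eq:chain} now states that $\Enc(i,w)$ has symbol $\alpha$ at $(B_0,y^*)$.

The decoder tries all seeds $\theta_2$, computes $\cL$ for each, reads a string off every polynomial in $\cL$, and tests whether it is a key with the asserted symbol. This takes polynomial time. \qed

\section{Extensions and open problems}\label{sec:open}
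Unless UEOPL is contained in FP, the best polynomial-time approximation of pure Nash equilibria in congestion games of degree $d$ is $d^{\Theta(d)}$. The same holds for weighted games, which contain the unweighted ones. In particular, adding global moves in the style of~\cite{CJ23} to the known algorithms could at best halve the exponent asymptotically.

We have not determined whether the right exponent is $d/2$, $d$, or something in between. The square root in our bound arises in Lemma~\ref{lem:clear}, where a factor of $\rho$ is spent on making a player park and another on making her honest. We also do not prove PLS-hardness. Lemma~\ref{lem:pipe} needs two keys for one index to count as a solution, since several keys could lower the levels of contradictory assertions at the same time. Finally, our argument needs large $d$. It does not locate the exact thresholds for linear congestion games or for cut games.

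\appendix
\section{Omitted proofs}
\paragraph{Proof of Claim~\ref{cl:line}.}
The defining problem of UEOPL~\cite{FGMS20} has successor and predecessor circuits $S$ and $P$ on bit strings, and a circuit $\Phi$ with non-negative integer values. They satisfy $P(\mathbf0)=\mathbf0\ne S(\mathbf0)$ and $\Phi(\mathbf0)=0$. Its solutions include:
\begin{enumerate}
\item[(1)] a string $x$ with $P(S(x))\ne x$;
\item[(2)] a string $x\ne S(x)$ with $P(S(x))=x$ and $\Phi(S(x))\le\Phi(x)$;
\item[(3)] distinct strings $x\ne S(x)$ and $y\ne S(y)$ with $\Phi(x)=\Phi(y)$ or $\Phi(x)<\Phi(y)<\Phi(S(x))$.
\end{enumerate}
In particular, every $x\ne S(x)$ with $\Phi(S(x))\le\Phi(x)$ is a solution.

Choose $n$ at least the length of the strings and of the values of $\Phi$, and pad the strings with zeros. Let $x$ be a key for $i$ if its padding is zero and $\Phi(x)\le i<\Phi(S(x))$. If $\mathbf0$ is not a key for $0$, it is already a solution. Otherwise, put $w_0=\mathbf0$. Let $\nxt(i,x)=x$ if $i+1<\Phi(S(x))$, and $\nxt(i,x)=S(x)$ otherwise.

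There is no key for $2^n-1$, and two keys for one index give a solution of type (3). Suppose that $x$ is a key for $i$ and $y=\nxt(i,x)$ is not a key for $i+1$. Then $y=S(x)\ne x$, $\Phi(y)=i+1$, and $\Phi(S(y))\le\Phi(y)$. If $S(y)\ne y$, then $y$ is a solution. If $S(y)=y$, then $P(y)$ differs from $x$ or from $y$, so one of them is a solution of type (1). \qed

\paragraph{Proof of Claim~\ref{cl:cost}.}
The resource $(p,e)$ has $n_e+1$ users if probe $p$ is used, and $n_e$ users otherwise. Summing the latencies over the sites $e$ gives the first statement, and summing over the probes $p$ gives the second. \qed

\paragraph{Proof of Claim~\ref{cl:logic}.}
Consider a gate with threshold $\theta$, and let $\Lambda\ge1$ be the sum of its input levels. By Claim~\ref{cl:cost}, the strategy that occupies the site costs between $\Lambda\omega$ and $(\Lambda+1)\omega\le2\Lambda\omega$, while the other costs $\theta\omega$. Recall that $K>2\rho$. If $\Lambda\le\theta/K$, then all players occupy the site and the output is false. If $\Lambda\ge K\theta$, then nobody occupies it and the output is true.

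(a) For $\theta=2K$, the output is false when all inputs are true, and true when some input is false. The statements about NOT, AND, and OR follow.

(b) The first statement follows from (a) by induction along the monotone circuit. For the second, the final AND shows that every wire has a port that is not false, and thus indicates a bit. By consistency, every literal that is $0$ under these bits has a false port. By induction, so does every gate of the monotone circuit that evaluates to $0$. Hence $F$ evaluates to $1$.

(c) Port $\alpha$ of view $\tau$ is true if output $\alpha$ of the reader has level at most $K^{2\tau-2}$, and false if it has level at least $K^{2\tau}$. One of the reader's two sites has at least $\kappa/2=K^6$ occupants, so every view is consistent. If view $\tau$ indicates $\alpha$, then output $\alpha$ has level below $K^{2\tau}$, and port $\alpha$ of view $\tau+1$ is true.

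(d) Let $\omega$ be the weight of the reader's probes. By Lemma~\ref{lem:budget} and Claim~\ref{cl:cost}, choosing $\alpha$ costs at most $(\lambda+1)\omega\le\mu\omega$. The other choice costs at least $H\omega>\rho\mu\omega$. So all players choose $\alpha$, output $\alpha$ has level $1$, and port $\alpha$ of every view is true. \qed

\end{document}
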